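\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\mfl}{\mathfrak l}
\newcommand{\ab}{{\operatorname{ab}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf D}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

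\title[Asymptotic shapes of quasi-isometries]{Asymptotic shapes of quasi-isometries\\ and rigidity of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quasi-isometric simply connected nilpotent Lie groups are conjectured to be isomorphic. We obtain three related results:
(i) the conjecture holds for every group whose asymptotic cone has no \emph{isolated factor}, an algebraic condition that allows cones with infinite-dimensional groups of bi-Lipschitz maps;
(ii) quasi-isometries of these groups satisfy a uniform asymptotic shape theorem with a power-saving error;
(iii) for arbitrary nilpotent groups, a quasi-isometry that is linear on the abelianization up to a power-saving error yields an isomorphism.
The main tool is a linearization theorem for bi-Lipschitz maps, proved by polynomial interpolation of their iterates.
\end{abstract}

\maketitle

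\section{Introduction and main results}

Throughout, $G$ and $H$ are connected, simply connected, nilpotent Lie groups with left-invariant Riemannian metrics. The results below can be read in three ways.
\begin{itemize}
\item[(i)] As progress on the quasi-isometric classification. It is conjectured that $G$ and $H$ are quasi-isometric only if they are isomorphic \cite{FM}, \cite[Conjecture 19.114]{Cor18}. Pansu \cite{P83,P89} proved that their associated Carnot groups $G_\infty$ and $H_\infty$ must be isomorphic. We prove the conjecture under a condition on $G_\infty$ alone.
\item[(ii)] As a shape theorem with an error term. A quasi-isometry gives rise to an ergodic family of metrics. The large scale behavior of such families, and of the cocycles that define them, was described by Cantrell and Furman \cite{CF}, Austin \cite{Austin} and Cantrell \cite{Cantrell}. Those results concern typical points and come with no rate. Here we obtain a power-saving rate, valid at every point.
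\item[(iii)] As a description of what the asymptotic cone forgets. The limit theorems just mentioned see only the leading part of the Lie bracket. We show that a rate of convergence with \emph{any} positive exponent recovers the whole bracket.
\end{itemize}

We need some terminology. Let $\g=\g^1\supset\g^2\supset\cdots\supset\g^{s+1}=0$ be the lower central series of the Lie algebra of $G$. The Lie algebra of $G_\infty$ is
\[
\g_\infty=V_1\oplus\dots\oplus V_s,\qquad V_j=\g^j/\g^{j+1}.
\]
We write $x\mapsto x^\ab$ for the projections of $G$ and $\g$ to $V_1$. Let $\Aut(\g_\infty)$ be the real algebraic group of \emph{graded} automorphisms. It is the semidirect product of its unipotent radical and a maximal reductive subgroup $L$, which is unique up to conjugacy \cite{Mostow}. The group $L$ acts faithfully and completely reducibly on $V_1$.

\begin{definition}\label{D:isolated}
An \textbf{isolated factor} of $G_\infty$ is an irreducible $L$-submodule $E\subset V_1$ such that the subalgebra generated by $E$ is an ideal of $\g_\infty$, and $L$ does not act faithfully on $V_1/E$.
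\end{definition}

\begin{example}\label{E:examples}
There is an isolated factor if $G_\infty$ has an abelian direct factor, or if $V_1$ itself is irreducible. There is none in the following cases.

(a) $\dim V_1\ge2$ and $L$ acts on $V_1$ by scalars. Then $L$ is faithful on each $V_1/E$.

(b) $\g_\infty=\R^p\ltimes\mathcal P$ is a jet algebra, where $\mathcal P$ is the space of polynomial maps $\R^p\to\R^q$ of degree at most $k$, $k\ge2$, and $\R^p$ acts by differentiation. Here $V_1$ is the sum of $\R^p$ and the space of homogeneous maps of degree $k$. The second summand is the centralizer of $\g_\infty^2$ in $V_1$, so $V_1$ is reducible. Choosing $L\supset\mathrm{GL}_p\times\mathrm{GL}_q$, we see that the two summands are the only irreducible submodules. Both are abelian and neither is an ideal. The case $p=q=1$ gives the model filiform algebras.

(c) $G_\infty$ is the group of unipotent upper triangular $n\times n$ matrices, $n\ge4$. The centralizer of $V_{s-1}$ shows that $V_1$ is reducible. Choosing $L$ to contain the diagonal torus, we see that submodules are spanned by simple root vectors. No proper nonempty set of these generates an ideal.
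\end{example}

A map is a \textbf{$(K,r_0)$-quasi-isometric embedding} if it changes distances by at most a factor $K$ and an additive error $r_0$.

\begin{mthm}\label{T:A}\hfill\\
Assume that $G_\infty$ has no isolated factor. If $H$ is quasi-isometric to $G$, then $H$ is isomorphic to $G$.

More precisely, for every $H$ with $\dim H=\dim G$ there is $\beta=\beta(G,H)>0$ with the following property. If for some $K$ and arbitrarily large $R$ the ball of radius $R$ in $G$ admits a $(K,R^\beta)$-quasi-isometric embedding into $H$, then $G\cong H$.
\end{mthm}

Neither group is assumed to be graded. The theorem separates all the groups that share a given cone without isolated factors.

For the next statement fix a composition series $0=V^{(0)}\subset\dots\subset V^{(m)}=V_1$ for the action of $\Aut(\g_\infty)$.

\begin{mthm}\label{T:B}\hfill\\
Assume that $G_\infty$ has no isolated factor. There is $\theta<1$, depending only on $G_\infty$, such that every quasi-isometry $G\to H$ has the form $\Phi\circ f$, where $\Phi:G\to H$ is an isomorphism and $f:G\to G$ satisfies
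\[
\big(f(x)^{-1}f(x\exp tX)\big)^\ab\ \in\ tX^\ab+V^{(i-1)}+O(t^\theta)
\]
uniformly over $x\in G$, $t\ge1$, and unit vectors $X\in\g$ with $X^\ab\in V^{(i)}$.
\end{mthm}

The term $V^{(i-1)}$ cannot be dropped. Many Carnot groups, among them the model filiform groups, have bi-Lipschitz shears that depend on an arbitrary Lipschitz function \cite{Xie}.

The third theorem makes no assumption on the groups.

\begin{mthm}\label{T:C}\hfill\\
Let $f:G\to H$ be a quasi-isometry. Suppose that for some linear map $T:\g^\ab\to\h^\ab$ and some $\theta<1$
\[
\big(f(x)^{-1}f(y)\big)^\ab=T\big((x^{-1}y)^\ab\big)+O\big(1+d(x,y)^\theta\big)\qquad(x,y\in G).
\]
Then $T$ is induced by an isomorphism $G\to H$.
\end{mthm}

\begin{mcor}\label{C:D}\hfill\\
Let $\Gamma<G$ and $\Lambda<H$ be lattices, and assume that $G_\infty$ has no isolated factor. Then $\Gamma$ and $\Lambda$ are quasi-isometric if and only if $G\cong H$. They are bi-Lipschitz equivalent if and only if some isomorphism $G\to H$ takes $\Gamma$ to a lattice with the same covolume as $\Lambda$.
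\end{mcor}

\medskip

Several comments are in order.

(1) The full conjecture is not proved here. Theorem~\ref{T:A} says nothing about cones with an isolated factor, in particular about cones with an abelian direct factor. The hypothesis enters only through the two Liouville theorems of \S\ref{sub:liouville}, both of which fail for abelian and Heisenberg groups.

(2) Groups with a common cone have so far been separated by invariants. These include the Betti numbers (Shalom \cite{Shalom}), the real cohomology ring (Sauer \cite{Sauer}, Gotfredsen and Kyed \cite{GK}), and the Dehn function (Llosa Isenrich, Pallier and Tessera \cite{LIPT}). Mukherjee, Samanta and Thandar \cite{MST} relate the cohomology isomorphism to the blow-downs of the quasi-isometry. Burago \cite{Burago} used this to find a nilpotent lattice that is not bi-Lipschitz equivalent to its proper finite index subgroups. Our proof uses no invariant; it constructs the isomorphism from the quasi-isometry.

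(3) Cornulier \cite{Cor19} showed that $G$ and $G_\infty$ are always $O(r^\beta)$-sublinearly bi-Lipschitz equivalent for some $\beta<1$. So a power of $R$ is the right kind of threshold in Theorem~\ref{T:A}.

(4) Delabie, Llosa Isenrich and Tessera \cite{DLT} proved that nilpotent groups with isomorphic cones are integrably measure equivalent. The preprint \cite{Das} announces the full conjecture for lattices, as a consequence of the assertion that integrable measure equivalence determines the Mal'cev completion. That assertion is incompatible with \cite{DLT}, and we make no use of it.

(5) Some ingredients come from elsewhere. We smooth maps with the center of mass of Buser and Karcher \cite{BK}, as Kleiner, M\"uller and Xie do \cite{KMX}. Towers of preserved coset foliations, built from normalizers and lowest weights, appear in work of Le Donne and Xie \cite{LDX} and Carrasco Piaggio \cite{CP}. Obtaining a vector field by interpolating the iterates of a map close to the identity is a known device in dynamics \cite{GV}. There the map is smooth on the scale of its displacement. Our maps are not, and Lemma~\ref{L:poly} is what makes up for this.

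\subsection*{Plan of the paper}\hfill\\
Section~\ref{sec:background} sets up a calculus on $G$ that is uniform over scales, and attaches a tower of subgroups to $G_\infty$. Section~\ref{sec:prep} provides two tools. The first, Theorem~\ref{T:lin}, applies to all nilpotent groups and may be of use elsewhere; it allows one to average bi-Lipschitz maps. The second is a pair of Liouville theorems on $G_\infty$. Section~\ref{sec:proofs} combines them to prove the main results.

\section{The Carnot group and its approximations}\label{sec:background}

\subsection{Regular norms}\label{sub:norms}\hfill\\
Choose complements so that $\g^j=V_j\oplus\dots\oplus V_s$. This identifies $\g$ with $\g_\infty$ as a vector space. We also identify each group with its Lie algebra by the exponential map. Thus the identity is $0$, and $uv$ or $u\cdot v$ denotes the group product.

Fix a Euclidean norm for which the $V_j$ are orthogonal. Let $\delta_r$ act on $V_j$ by $r^j$, and put
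\[
|v|_r=|\delta_{1/r}v|,\qquad B(R)=\{x:|x|_R\le1\}.
\]
Then
\begin{equation}\label{e:scales}
(r/\ell)^s\,|v|_r\le|v|_\ell\le(r/\ell)\,|v|_r\qquad(r\le\ell).
\end{equation}
Call the norm \textbf{regular}, with constant $C_0$, if every component $V_i\times V_j\to V_k$ of the bracket has norm at most $C_0$, and every component $V_1\otimes V_j\to V_{j+1}$ has a right inverse of norm at most $C_0$. Passing to $|\cdot|_r$ multiplies the norm of the first kind of component by $r^{i+j-k}$. Hence $|\cdot|_r$ is regular with the same constant for all $r\ge1$.

We write $a\lesssim b$ or $a=O(b)$ for an inequality up to a constant, and $v=O_r(b)$ for $|v|_r\lesssim b$. Constants depend on the normed algebra only through $C_0$ and the dimension. They may also depend on fixed exponents and on the constants in the hypotheses. The exponents that we produce never depend on such constants. The parameter $\eps$ is taken small in terms of all of these.

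Fix an orthonormal basis of $V_1$. We shall use the following standard fact.
\begin{equation}\label{e:ballbox}
\parbox{0.8\textwidth}{If $r\ge1$ and $|u|_r\lesssim1$, then $u$ is a product of boundedly many elements $tX$, with $X$ in the basis and $|t|\lesssim r$.}
\end{equation}
To see it, rescale to $r=1$ and remove the components of $u$ in $V_1,V_2,\dots$ one after another by iterated group commutators. In particular, for $R\ge1$ the set $B(R)$ is comparable to the Riemannian ball of radius $R$.

\subsection{Derivatives of maps and of vector fields}\hfill\\
In this subsection $G$ and $H$ are given by two brackets on the same graded normed space. Both are regular, and they differ by $O(\eps)$. Usually $H=G$.

For a smooth map $F$ from a domain in $G$ to $H$, let $\omega(F)(x)$ be its differential at $x$ in the left-invariant frames, and put
\[
A(F)=\omega(F)-I,\qquad \Delta(F,F')(x)=F(x)^{-1}F'(x).
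\]
The chain rule reads $\omega(F\circ F')=(\omega(F)\circ F')\,\omega(F')$.

A \textbf{field} is a smooth $\g$-valued function $V$ on a domain in $G$, viewed as a vector field in the left-invariant frame. Put
\[
\nabla V(X)=\nabla_XV=XV+[X,V]\qquad(X\in\g).
\]
This connection is flat: $[\nabla_X,\nabla_Y]=\nabla_{[X,Y]}$. Its parallel fields are $x\mapsto\Ad(x)^{-1}v$. If $H=G$ and $U=\Delta(F,F')$, the formula for the differential of the exponential map gives
\begin{equation}\label{e:gauge}
A(F')-A(F)=\frac{1-e^{-\ad U}}{\ad U}\,\big(\nabla U+[A(F),U]\big).
\end{equation}

\begin{lemma}\label{L:incr}
Let $r\ge1$ and $|u|_r\lesssim1$. If $|A(F)|\lesssim\eps$ and $|\nabla V|\lesssim\eps$ on $x\cdot B(Cr)$, then
\[
F(x)^{-1}F(xu)=u+O_r(\eps),\qquad \Ad(u)V(xu)-V(x)=O_r(\eps).
\]
\end{lemma}

\begin{proof}
Let first $u\in V_1$, so that $|u|\lesssim r$. The curve $t\mapsto F(x\cdot tu)$ has velocity $u+A(F)u=u+O_r(\eps)$, by \eqref{e:scales}. The derivative of $\Ad(tu)V(x\cdot tu)$ is $\Ad(tu)\nabla_uV=O_r(\eps)$. Integrate over $0\le t\le1$, working in the regular norm $|\cdot|_r$. The general case follows from \eqref{e:ballbox}.
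\end{proof}

Suppose now that $H=G$, $\ell\ge1$ and $|u|_\ell\lesssim\eps$. Put $\lambda=\max(\eps^{1/s},1/\ell)$ and apply the lemma with $r=\lambda\ell$. We obtain
\begin{equation}\label{e:small}
\begin{aligned}
F(x)^{-1}F(xu)&=u+O_\ell(\lambda\eps),\\
V(xu)&=V(x)+O_\ell(\lambda\eps)&&\text{if }|V|_\ell\lesssim\eps,\\
\Delta(\id,F)(xu)&=\Delta(\id,F)(x)+O_\ell(\lambda\eps)&&\text{if }|\Delta(\id,F)|_\ell\lesssim\eps.
\end{aligned}
\end{equation}

An \textbf{$\eps$-map} on $B(R)$, $R\ge1$, is a smooth map with $|A(F)|\lesssim\eps$ and $|F(0)|_R\lesssim\eps$. Such a map is injective on $B(R/C)$. For $|u|\ge1$ use Lemma~\ref{L:incr} at the scale where $|u|_r=1$, and for $|u|\le1$ integrate along $x\cdot tu$. By lifting paths, the inverse is defined on a ball $B(R/C')$, and it is again an $\eps$-map.

\emph{Convention on domains.} Constructions that start from data on $B(R)$ produce objects on $B(R/C)$. Each argument performs a bounded number of them, so we leave this shrinking implicit.

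\begin{lemma}[Smoothing]\label{L:smooth}
Let $r\ge1$, and let $F$ be a measurable map with $F(x)^{-1}F(xu)=u+O_r(\eps)$ for $|u|_r\le1$. There is a smooth map $F^r$, whose value at $x$ depends only on $F|_{x\cdot B(r)}$, such that
\[
|A(F^r)|_r\lesssim\eps,\qquad|\Delta(F,F^r)|_r\lesssim\eps.
\]
The operation $F\mapsto F^r$ is defined for all locally bounded measurable maps. If $F_t(x)$ is a polynomial in $t$ of degree at most $d$, then $F^r_t(x)$ is a polynomial in $t$ of degree bounded in terms of $d$ and $s$.
\end{lemma}

Here and below, the norm $|\cdot|_r$ of a linear map is its operator norm for $|\cdot|_r$.

\begin{proof}
Let $\psi$ be a smooth even probability density supported inside $B(1)$, and $\psi_r$ its image under $\delta_r$. Define $F^r(x)$ to be the solution $b$ of
\[
\int\big(b^{-1}F(y)\big)\,\psi_r(x^{-1}y)\,dy=0 .
\]
The $V_j$-component of the left side is $-b_j$ plus a polynomial in $b_1,\dots,b_{j-1}$. So there is a unique solution. It is a polynomial in finitely many moments $\int P(F(y))\psi_r(x^{-1}y)\,dy$, where the $P$ are polynomials. This gives smoothness and the last assertion.

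The construction commutes with left translations. For the estimates we may thus assume $r=1$, $x=0$ and $F(0)=0$. The moments and their first derivatives at $0$ are then within $O(\eps)$ of those of the identity map of $G$. For that map the solution is $b=x$, because $\psi$ is even.
\end{proof}

\subsection{A tower of subgroups of the Carnot group}\label{sub:tower}\hfill\\
We define $\Aut(\g_\infty)$-invariant graded subalgebras $0=\n_0\subset\n_1\subset\dots\subset\n_q=\g_\infty$. Given $\n_{j-1}\ne\g_\infty$, let $\p_j$ be its normalizer, which is strictly larger. Let $w_j$ be the lowest degree that occurs in $\p_j/\n_{j-1}$, and let $W_j$ be a minimal nonzero invariant subspace in that degree. Let $\n_j$ be the preimage of the subalgebra generated by $W_j$.

Denote the corresponding subgroups by $N_{j-1}\subset N_j\subset P_j$. The unipotent radical acts trivially on the irreducible module $W_j$. So the action on $W_j$ is given by a representation $\pi_j$ of $L$. We use the same symbol for the representation of the Lie algebra $\mfl$ of $L$.

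\begin{lemma}\label{L:faithful}
If $G_\infty$ has no isolated factor, then $\bigoplus_{i\ne j}\pi_i$ is faithful for every $j$.
\end{lemma}

\begin{proof}
Suppose the kernel $L_0$ is nontrivial. It is normal in $L$, so it acts completely reducibly. For an $L_0$-module $U$ let $[L_0,U]$ be the sum of its nontrivial irreducible submodules.

The group $L_0$ acts trivially on $\n_i/\n_{i-1}$ for $i\ne j$, and nontrivially on $V_1$. Hence $w_j=1$ and $[L_0,W_j]\ne0$. By irreducibility $[L_0,W_j]=W_j$. Therefore $E=[L_0,V_1]$ lies in $\n_j$ and projects isomorphically onto $W_j$. In particular it is an irreducible $L$-module.

Let $\mathfrak e$ be the subalgebra generated by $E$. Since $\n_j=\mathfrak e+\n_{j-1}$, we have $[L_0,\g_\infty]=[L_0,\n_j]\subset\mathfrak e$. If $X\in V_1$ is fixed by $L_0$, then $\ad X$ commutes with $L_0$, so $[X,E]\subset[L_0,\g_\infty]\subset\mathfrak e$. Such $X$ together with $E$ span $V_1$. Hence $\mathfrak e$ is an ideal. As $L_0$ is trivial on $V_1/E$, the module $E$ is an isolated factor.
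\end{proof}

\section{Preparation for the proofs}\label{sec:prep}

\subsection{A linearization theorem}\hfill\\
The differential of a map satisfies the Maurer--Cartan equation, which is nonlinear. For this reason an average of differentials is usually not a differential. The following theorem replaces maps by objects that can be averaged.

\begin{theorem}[Linearization]\label{T:lin}\hfill\\
For every $M$ there is $c\in(0,1]$ such that the following holds for every regular norm, small $\eps$, and $1\le R\le\eps^{-M}$.
\begin{itemize}
\item[(a)] If $F:B(R)\to G$ has $|A(F)|\lesssim\eps$, there is a field $V$ on $B(R/C)$ with $\nabla V=A(F)+O(\eps^{1+c})$.
\item[(b)] If a field $V$ on $B(R)$ has $|\nabla V|\lesssim\eps$, there is a map $F:B(R/C)\to G$ with $A(F)=\nabla V+O(\eps^{1+c})$.
\end{itemize}
\end{theorem}

The point is that $M$ is arbitrary. The naive choice $V=\Delta(\id,F)$ works for $M<1/s$. Beyond that range the brackets in \eqref{e:gauge} need not be small.

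The proof is an induction on $M$, and needs a relative statement that also keeps track of displacements. Let $1\le\ell\lesssim R$. Say that $V$ \textbf{represents} the pair $(F,F')$ at scale $\ell$, with error $\eta$, if
\[
A(F')-A(F)=\nabla V+O(\eta),\qquad\Delta(F,F')=V+O_\ell(\eta).
\]
Let $S(M)$ be the statement that there is $c\in(0,1]$ such that, for every regular norm and $\ell\le\eps^{-M}$, the following hold.
\begin{itemize}
\item[(Lin)] Every pair of $\eps$-maps with $|\Delta(F,F')|_\ell\lesssim\eps$ is represented at scale $\ell$ by some field, with error $\eps^{1+c}$.
\item[(Real)] If $F$ is an $\eps$-map, $|\nabla V|\lesssim\eps$ and $|V|_\ell\lesssim\eps$, then $V$ represents some pair $(F,F')$ at scale $\ell$, with error $\eps^{1+c}$.
\end{itemize}
There is no upper bound on $R$ in $S(M)$.

A \textbf{polynomial family} of degree $d$ is a family of maps $p_t$ such that $t\mapsto p_t(x)$ is a polynomial of degree at most $d$ with coefficients smooth in $x$. Pointwise products of such families, and the functions $A(p_t)$, are polynomial in $t$ of bounded degree. So a bound on $A(p_t)$ at enough integers gives a bound on any bounded interval, and also bounds the derivatives in $t$.

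\begin{lemma}[Interpolation by polynomial families]\label{L:poly}\hfill\\
Assume $S(M)$ and let $M'<M$. For every $d$ there is $d'$ such that the following holds for each sufficiently large integer $D$, and small $\eps$. Let $1\le\ell\le\eps^{-M'}$ with $\ell=o(R)$. Let $F_0,\dots,F_D$ be $\eps$-maps and $q_t$ a polynomial family of degree $d$ with
\[
|\Delta(F_i,q_i)|_\ell\lesssim\eps\qquad(0\le i\le D).
\]
Then there is a polynomial family $p_t$ of degree $d'$ with
\[
|A(p_i)|\lesssim\eps,\qquad|\Delta(F_i,p_i)|_\ell\lesssim\eps\qquad(0\le i\le D).
\]
\end{lemma}

\begin{proof}
Let $c$ be the exponent in $S(M)$ and put $\sigma=c/(2s)$. We prove the lemma, for all regular norms at once, under the additional assumption $\ell\le\eps^{-k\sigma}$, by induction on $k$.

For $1\le r\le\ell$ consider the assertion
\begin{itemize}
\item[$(*_r)$] there is a polynomial family $p_t$ of bounded degree with $|A(p_i)|_r\lesssim\eps$ and $|\Delta(F_i,p_i)|_\ell\lesssim\eps$ for $0\le i\le D$.
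\end{itemize}
We want $(*_1)$. By Lemma~\ref{L:incr} for $F_i$, the maps $q_i$ satisfy the hypothesis of Lemma~\ref{L:smooth} at scale $\ell$. So the smoothed family $q_t^\ell$ gives $(*_\ell)$. This settles the case $k=0$.

For $k\ge1$, choose $\kappa>0$ so small that $\alpha=\eps^{1-s\kappa}$ satisfies
\[
\alpha^{1+c}\le\eps^{1+c/2},\qquad\eps^{-M'}\le\alpha^{-M}.
\]
It suffices to deduce $(*_{r'})$ from $(*_r)$, where $r'=\max(1,\eps^\kappa r)$. We use the regular norm $|\cdot|_{r'}$ as the basic norm, so that the scale $\ell$ becomes $\ell/r'$.

Let $p_t$ be given by $(*_r)$. By \eqref{e:scales}, $|A(p_i)|_{r'}\lesssim\alpha$. The smoothed maps $F_i'=F_i^{r'}$ satisfy $|A(F_i')|_{r'}\lesssim\eps$ and $|\Delta(p_i,F'_i)|_\ell\lesssim\eps$. By (Lin), with $\alpha$ in place of $\eps$, there are fields $Z_i$ with
\[
\nabla Z_i=A(F_i')-A(p_i)+O_{r'}(\eps^{1+c/2}),\qquad|Z_i|_\ell\lesssim\eps .
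\]
Let $e$ bound the degree of $A(p_t)$ in $t$; we may assume $D\ge e$. Let $\bar Z_t$ be the Lagrange polynomial of degree $e$ through $Z_0,\dots,Z_e$. Lagrange interpolation commutes with $\nabla$ and reproduces $A(p_t)$ exactly. Hence, for all $0\le i\le D$,
\[
\nabla\bar Z_i=-A(p_i)+O_{r'}(\eps),\qquad|\bar Z_i|_\ell\lesssim\eps .
\]
Apply (Real), again with parameter $\alpha$, to $p_i$ and $\bar Z_i$. We obtain maps $F''_i$ with
\[
|A(F_i'')|_{r'}\lesssim\eps,\qquad\Delta(p_i,F''_i)=\bar Z_i+O_\ell(\eps^{1+c/2}).
\]

These maps have the derivative bound we want. They need not lie on a polynomial family, but they are closer to one than the $F_i$ were. Put $q'_t(x)=p_t(x)\cdot\bar Z_t(x)$ and $\ell_1=\max(r',\eps^\sigma\ell)$. Then $\Delta(F''_i,q'_i)=O_\ell(\eps^{1+c/2})$, so
\[
|\Delta(F_i'',q_i')|_{\ell_1}\lesssim\eps,\qquad \ell_1/r'\le\eps^{-(k-1)\sigma}.
\]
The induction hypothesis, for the norm $|\cdot|_{r'}$, gives a polynomial family $p'_t$ with $|A(p'_i)|_{r'}\lesssim\eps$ and $|\Delta(F''_i,p'_i)|_{\ell_1}\lesssim\eps$. It follows that $|\Delta(F_i,p_i')|_\ell\lesssim\eps$. This is $(*_{r'})$.

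At most $M'/\kappa+1$ such steps lead from $r=\ell$ to $r=1$. Neither their number nor the degrees that occur depend on $D$, so $D$ can be chosen last.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lin}]\hfill\\
It suffices to prove $S(M)$ for all $M$. Indeed, we may normalize $F(0)=0$ by a left translation, and $V(0)=0$ by subtracting a parallel field. Then $|\Delta(\id,F)|_R\lesssim\eps$ and $|V|_R\lesssim\eps$ by Lemma~\ref{L:incr}, and we take $\ell=R$.

If $\ell\le\eps^{-1/(2s)}$, then $|U|_\ell\lesssim\eps$ implies $|U|\lesssim\eps^{1/2}$. By \eqref{e:gauge}, the choices $V=\Delta(F,F')$ and $F'=F\cdot V$ prove $S(1/(2s))$ with $c=1/2$.

Assume $S(M)$ with $M\ge1/(2s)$, and put $\gamma=1/(8s^2)$. We prove $S(M+\gamma/(2s))$. We may suppose $\ell\ge\eps^{-1/(2s)}$. Fix $a\in(0,\gamma/2]$, small in terms of $M$, and put
\[
n=\lfloor\eps^{-a}\rfloor,\qquad\alpha=n\eps .
\]
When \eqref{e:small} is used with parameter $\alpha$ or $\eps$, we have $\lambda\le\eps^{1/(2s)}$. In Steps 1 and 2 we allow $\ell\le\eps^{-M-\gamma/s}$.

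\smallskip
\emph{Step 1.} Let $g$ be an $\eps$-map whose displacement $U=\Delta(\id,g)$ satisfies $|U|_\ell\lesssim\eps$. We claim that there are an $\eps$-map $h$ and a field $W$ with
\begin{equation}\label{e:model}
A(h)=\nabla W+O(\eps/n),\qquad \Delta(\id,h)=U+O_\ell(\eps^{1+\gamma}),\qquad W=U+O_\ell(\eps^{1+\gamma}).
\end{equation}

Let $D$ be large. For $k\le nD$ the iterate $g^k$ is an $\alpha$-map with $|\Delta(\id,g^k)|_\ell\lesssim\alpha$. So it moves points by $o(R)$, and \eqref{e:small} gives $U\circ g^k=U+O_\ell(\alpha\eps^{1/(2s)})$. Multiplying these displacements, we find
\[
\Delta(\id,g^k)=kU+O_\ell(n\alpha\eps^{1/(2s)}+\alpha^2)=kU+O_\ell(\eps^{1+2s\gamma}).
\]
Put $F_i=g^{ni}$, $q_t(x)=x\cdot(tnU(x))$ and $\ell'=\eps^{2\gamma}\ell$. Then $|\Delta(F_i,q_i)|_{\ell'}\lesssim\alpha$. For small $a$ we have $1\le\ell'\le\eps^{-(M-\gamma)}\le\alpha^{-(M-\gamma/2)}$. Lemma~\ref{L:poly} gives a polynomial family with $|A(p_i)|\lesssim\alpha$ and $\Delta(F_i,p_i)=O_{\ell'}(\alpha)=O_\ell(\eps^{1+\gamma})$. Thus
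\begin{equation}\label{e:family}
|A(p_t)|\lesssim\alpha,\qquad\Delta(\id,p_t)=tnU+O_\ell(\eps^{1+\gamma})
\end{equation}
for $t=0,\dots,D$.

Replace $p_t$ by $p_t\circ p_0^{-1}$. This is again a polynomial family, it satisfies \eqref{e:family} by \eqref{e:small}, and now $p_0=\id$. Since $D$ exceeds the degrees involved, the bounds \eqref{e:family} hold for $0\le t\le1$ and may be differentiated in $t$. Put
\[
h=p_{1/n},\qquad W=\frac1n\,\frac{\partial}{\partial t}\Big|_{t=0}\Delta(\id,p_t).
\]
By \eqref{e:gauge}, $n\nabla W=\partial_t|_{t=0}A(p_t)$. Taylor's formula gives $A(h)=\nabla W+O(\alpha/n^2)$, and \eqref{e:model} follows.

\smallskip
\emph{Step 2: {\rm(Lin)} and {\rm(Real)} for $F=\id$.} Put $\ell''=\eps^{\gamma/s}\ell$. Then $1\le\ell''\le\eps^{-M}$. By \eqref{e:scales}, a quantity $O_\ell(\eps^{1+\gamma})$ is $O_{\ell''}(\eps)$, and a quantity $O_{\ell''}(\eps)$ is $O_\ell(\eps^{1+\gamma/s})$.

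Given $g$, take $h$ and $W$ from Step 1. By $S(M)$, some $W'$ represents $(h,g)$ at scale $\ell''$. Then $W+W'$ represents $(\id,g)$ at scale $\ell$, with error $\eps^{1+c_1}$, where $c_1=\min(c,a,\gamma/s)$.

Given $V$, let $g_t$ be its flow. By \eqref{e:gauge}, $\partial_t\omega(g_t)=(\nabla V\circ g_t)\,\omega(g_t)$. So $g_1$ is an $\eps$-map. By \eqref{e:small}, $\Delta(\id,g_1)=V+O_\ell(\eps^{1+\gamma})$. Apply Step 1 to $g_1$. Then $|\nabla(V-W)|\lesssim\eps$ and $|V-W|_{\ell''}\lesssim\eps$. By $S(M)$, the field $V-W$ represents some pair $(h,g)$ at scale $\ell''$. Hence $V$ represents $(\id,g)$ at scale $\ell$, with error $\eps^{1+c_1}$.

\smallskip
\emph{Step 3: transport of fields.} Now let $\ell\le\eps^{-M-\gamma/(2s)}$. Let $F$ be an $\eps$-map, and let $|\nabla V|\lesssim\eps$ and $|V|_\ell\lesssim\eps$. We claim that for some $c_2>0$ there is a field $V'$ with
\begin{equation}\label{e:transport}
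\nabla V'=(\nabla V)\circ F+O(\eps^{1+c_2}),\qquad V'=V\circ F+O_\ell(\eps^{1+c_2}).
\end{equation}
For small $a$, Step 2 applies with $\alpha$ in place of $\eps$. So $nV$ represents some pair $(\id,g)$ with error $\alpha^{1+c_1}$. Put $g'=F^{-1}\circ g\circ F$. By the chain rule, and by \eqref{e:small} for $F^{-1}$,
\[
A(g')=A(g)\circ F+O(\eps),\qquad\Delta(\id,g')=\Delta(\id,g)\circ F+O_\ell(\alpha\eps^{1/(2s)}).
\]
By Step 2 again, some field $nV'$ represents $(\id,g')$ with error $\alpha^{1+c_1}$. Dividing by $n$ gives \eqref{e:transport}.

\smallskip
\emph{Step 4: general $F$.} If $g$ and $F$ are $\eps$-maps and $F'=g\circ F$, then
\[
A(F')-A(F)=A(g)\circ F+O(\eps^2),\qquad\Delta(F,F')=\Delta(\id,g)\circ F .
\]
For (Lin), represent $(\id,F'\circ F^{-1})$ by Step 2 and transport the field by $F$. For (Real), transport $V$ by $F^{-1}$, realize the result by a pair $(\id,g)$, and put $F'=g\circ F$. This completes the induction.
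\end{proof}

We can now average a map over its translates.

\begin{prop}\label{P:average}
Let $N\ge1$. Let $G$ and $H$ be given by two regular brackets on the same graded normed space, differing by $O(\eps)$. Suppose that a map $F$ from $B(\eps^{-2N})\subset G$ to $H$ satisfies $|A(F)|\lesssim\eps$. Then there is a linear map $\varphi=I+O(\eps)$ with
\[
\big|\varphi[X,Y]_\g-[\varphi X,\varphi Y]_\h\big|\lesssim\eps^N|X||Y| .
\]
\end{prop}

\begin{proof}
Let $c$ be given by Theorem~\ref{T:lin} for $M=2N$. Suppose that $|A(F)|\lesssim\eps$ and that $\omega(F)$ has oscillation $O(\eta)$ on $B(R)$, where $\eta\le\eps$ and $\eta^{-c}\lesssim R\le\eps^{-2N}$. We construct $F'$ such that $|A(F')|\lesssim\eps$ and $\omega(F')$ has oscillation $O(\eta^{1+c})$ on $B(\eta^cR)$.

Normalize $F(0)=0$. For $y\in B(R/C)$ put $F_y(x)=F(y)^{-1}F(yx)$. Then $\omega(F_y)(x)=\omega(F)(yx)$, so $g_y=F_y\circ F^{-1}$ is an $\eta$-map of $H$. Approximate the average $\int A(g_y)\psi_{R/C}(y)\,dy$ uniformly, to within $\eta^2$, by a finite convex combination. Apply Theorem~\ref{T:lin}(a) to each term, form the same combination of the resulting fields, and apply Theorem~\ref{T:lin}(b). We obtain a map $g$ such that $F'=g\circ F$ satisfies
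\[
\omega(F')(x)=\int\omega(F)(yx)\,\psi_{R/C}(y)\,dy+O(\eta^{1+c}).
\]
For $x\in B(\eta^cR)$, right translation by $x$ changes $\psi_{R/C}$ by $O(\eta^c)$ in $L^1$. So the integral has oscillation $O(\eta^{1+c})$ there, as required.

Start with $\eta=\eps$ and $R=\eps^{-2N}$, and repeat until $\eta\le\eps^N$. This takes a bounded number of steps, and the ratio $R/\eta$ does not change. At the end $\eta\ge\eps^{2N}$, so $R\ge1/\eps$. The differential $\omega$ of the final map satisfies the Maurer--Cartan equation
\[
X(\omega Y)-Y(\omega X)=\omega[X,Y]_\g-[\omega X,\omega Y]_\h .
\]
Put $\varphi=\omega(0)$. Integrate the equation against $\psi$, and integrate by parts on the left. Since $\omega=\varphi+O(\eps^N)$ on the support of $\psi$, the estimate follows.
\end{proof}

\subsection{Two Liouville theorems}\label{sub:liouville}\hfill\\
In this subsection we work on a fixed Carnot group $G_\infty$ \emph{without isolated factors}, with the tower of \S\ref{sub:tower}. Choose an $L$-invariant splitting
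\[
V_1=U_1\oplus\dots\oplus U_m,\qquad V^{(i)}=U_1\oplus\dots\oplus U_i .
\]
Take the $U_i$ to be orthogonal, and fix an orthonormal basis of $V_1$ adapted to the splitting. The projection $\Aut(\g_\infty)\to L$ keeps the diagonal blocks of an automorphism.

\begin{prop}[Maps]\label{P:liouville}
Let $g$ be a homeomorphism of $G_\infty$ that is bi-Lipschitz for a Carnot--Carath\'eodory metric. Then the projection $a(x)\in L$ of its Pansu differential $Dg(x)$ is almost everywhere constant.
\end{prop}

\begin{proof}
By \cite{P89}, for almost every $x$ the maps $u\mapsto\delta_{1/r}(g(x)^{-1}g(x\cdot\delta_ru))$ converge locally uniformly, as $r\to0$, to a graded automorphism $Dg(x)$.

We first show by induction that $g$ maps left cosets of $N_j$ onto left cosets of $N_j$. Assume this for $N=N_{j-1}$. The cosets $N$ and $yN$ are at finite Hausdorff distance if and only if $y\in P_j$. Indeed, if $y\in P_j$ then $yN=Ny$. Conversely, finite distance makes the polynomial map $n\mapsto Ny^{-1}n$ from $N$ to $N\backslash G_\infty$ bounded, hence constant. Therefore $g$ permutes the cosets of $P_j$.

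Let $Y\in\n_j$ be homogeneous of degree $w=w_j$, and consider the curve
\[
\xi_x(t)=g(x)^{-1}g(x\cdot tY)\,N\ \in\ P_j/N .
\]
The component of degree $k$ of $\xi_x(t)^{-1}\xi_x(t')$ is $O(|t-t'|^{k/w})$, and only degrees $k\ge w$ occur in $P_j/N$. So $\xi_x$ is locally Lipschitz. If $g$ is Pansu differentiable at $x\cdot tY$, the velocity of $\xi_x$ at $t$ is $\pi_j(a(x\cdot tY))Y\in W_j$. By Fubini's theorem, $\xi_x$ stays in $N_j/N$ for almost every $x$. By continuity it does so for every $x$. The elements $tY$ and $N$ generate $N_j$, so $g(xN_j)\subset g(x)N_j$. The same argument applies to $g^{-1}$, which completes the induction.

Call a function \emph{$N_j$-invariant} if each right translation by $N_j$ preserves it almost everywhere. We record two properties.

(I) \emph{$\pi_j(a)$ is $N_{j-1}$-invariant.} This holds because $\xi_{xn}=\xi_x$ for $n\in N_{j-1}$.

(II) \emph{If $\pi_j(a)$ is $N_j$-invariant, then it is $G_\infty$-invariant.} In this case $\xi_x(t)=t\,\pi_j(a(x))Y$ for almost every $x$. So the elements
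\[
z_S(x)=\delta_{1/S}\big(g(x)^{-1}g(x\cdot S^wY)\big)\in P_j
\]
are bounded and project to $\pi_j(a(x))Y$. For fixed $x$ and $y$ we have $d(x\cdot S^wY,y\cdot S^wY)=o(S)$ as $S\to\infty$. Hence $z_S(x)-z_S(y)\to0$, which proves (II).

Now we show by induction on $j$ that $a$ is $N_j$-invariant. Suppose that it is $N_{j-1}$-invariant. Then $\pi_i(a)$ is $N_j$-invariant for $i<j$ by (II), and for $i>j$ by (I). By Lemma~\ref{L:faithful}, $a$ is $N_j$-invariant. The case $j=q$ is the proposition.
\end{proof}

The linear version comes with a rate.

\begin{prop}[Fields]\label{P:linliouville}
There is $\theta_0>0$ with the following property. If $t$ is large and $V$ is a field on $B(t^2)\subset G_\infty$ with $|\nabla V|\le1$, then there is $\bar b\in\mfl$ such that
\[
t^{-1}\big(V(x\cdot tX)-V(x)\big)^\ab\ \in\ \bar bX+V^{(i-1)}+O(t^{-\theta_0})
\]
for $|x|_t\lesssim1$ and every basis vector $X\in U_i$.
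\end{prop}

\begin{proof}
Subtract a parallel field so that $V(0)=0$. Replace $V$ by $\delta_{1/t}\circ V\circ\delta_t$, which is defined on $B(t)$. Write $\nabla V=\sum_kA_k$, where $A_k$ raises degrees by $k$. Then $|A_k|\lesssim t^{-k}$. Put
\[
\partial V(x,u)=\Ad(u)V(xu)-V(x),
\]
so that $\partial V(x,uv)=\partial V(x,u)+\Ad(u)\partial V(xu,v)$. By Lemma~\ref{L:incr},
\begin{equation}\label{e:holder}
|\partial V(x,u)|_r\lesssim1\qquad\text{if }|u|_r\lesssim1\text{ and }r\ge1/t .
\end{equation}
In particular $|V|_S\lesssim1$ on $B(S)$ for $S\ge1$.

Call a function $\phi$ \emph{negligible} if there are $\kappa>0$ and $k$, depending only on $G_\infty$, such that
\[
\Big|\int\phi\chi\Big|\lesssim t^{-\kappa}\|\chi\|_{C^k}\qquad\text{for all smooth $\chi$ supported in }B(t^\kappa).
\]
If $\phi$ depends on an auxiliary group element, we require this uniformly for that element in $B(t^\kappa)$. Differential operators with polynomial coefficients, right translations and the adjoint action all preserve negligibility. Indeed, on $B(t^{\kappa'})$ they cost a factor $t^{C\kappa'}$, and we may take $\kappa'$ much smaller than $\kappa$. We say that a linear relation holds \emph{weakly} if it holds up to a negligible function.

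\smallskip
\emph{Step 1.} The $A_k$ with $k>0$ are negligible. For $X\in V_i$ and $Y\in V_j$, flatness of $\nabla$ gives, in degree $i+j$,
\[
A_0[X,Y]-[A_0X,Y]-[X,A_0Y]=X(A_iY)-Y(A_jX).
\]
So $A_0$ is weakly a graded derivation. Let $b(x)\in\mfl$ be the $\mfl$-component of a fixed linear projection of $A_0(x)$ to the Lie algebra of $\Aut(\g_\infty)$. The function $b$ is bounded.

\smallskip
\emph{Step 2: for $Y\in\n_j$, we have $\nabla_YV\in\n_j$ weakly.} Assume this for $\n=\n_{j-1}$. By integration, $\partial V(\cdot,n)\in\n$ weakly for $n\in N_{j-1}$. Let $y\in P_j$ with $|y|\le1$. Apply the cocycle identity to both sides of $ny=y(y^{-1}ny)$. This gives, weakly,
\[
\Ad(n)^{-1}\partial V(x,y)=\partial V(xn,y)\mod\n .
\]
The right side is bounded, by \eqref{e:holder}.

Let $\chi$ be supported in $B(t^{\kappa'})$ with $\|\chi\|_{C^k}\le1$, and put $v=\int\partial V(x,y)\chi(x)\,dx$. For a unit vector $Z\in\n$, the polynomial $\tau\mapsto\Ad(-\tau Z)v \bmod\n$ is then $O(t^{C\kappa'})$ for $|\tau|\le t^\kappa$. So its linear coefficient $-[Z,v]\bmod\n$ is $O(t^{C\kappa'-\kappa})$. Since $\p_j$ is the normalizer of $\n$, we conclude that $\partial V(\cdot,y)\in\p_j$ weakly, uniformly in $y$.

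For $Y\in\p_j$, moving the translation onto $\chi$ gives
\[
\int\partial V(x,\tau Y)\chi(x)\,dx=\tau\int(\nabla_YV)\chi+O(\tau^2t^{C\kappa'}).
\]
Taking $\tau$ to be a small negative power of $t$, we get $\nabla_YV\in\p_j$ weakly.

Now let $Y\in\n_j$ have degree $w=w_j$. The components of $\nabla_YV$ of degree less than $w$ lie weakly in $\n$, by the definition of $w$. The component of degree $w$ is $A_0Y$, which lies weakly in $\n_j$ by Step 1. The higher components are negligible. Thus the assertion holds for these $Y$ and for $Y\in\n$. It extends to the algebra $\n_j$ that they generate, because $\nabla_{[Y,Y']}=[\nabla_Y,\nabla_{Y'}]$.

\smallskip
\emph{Step 3.} We prove the weak analogues of (I) and (II) for $b$. Let $Y\in\n_j$ be a unit vector of degree $w=w_j$.

For $Z\in\n_{j-1}$, Step 2 shows that both $[Z,\nabla_YV]$ and $\nabla_Z\nabla_YV=\nabla_Y\nabla_ZV+\nabla_{[Z,Y]}V$ lie weakly in $\n_{j-1}$. So does their difference $Z(\nabla_YV)$. In degree $w$ this says that $Z(\pi_j(b)Y)$ is negligible. Integrating, we see that $\pi_j(b)$ is weakly $N_{j-1}$-invariant. This is (I).

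Suppose that $\pi_j(b)$ is weakly $N_j$-invariant. Let $\Pi:\g_\infty\to W_j$ be a linear map that vanishes in degrees other than $w$ and extends the quotient map on $\n_j\cap V_w$. Let $S$ be a small positive power of $t$. Then, weakly,
\[
\pi_j(b(x))Y=S^{-w}\int_0^{S^w}\Pi\big(A_0(x\cdot\tau Y)Y\big)\,d\tau=S^{-w}\,\Pi\big(V(x\cdot S^wY)-V(x)\big).
\]
We compare the right side at $x$ and at $xu$, for $x,u\in B(S^{1/2})$. The values $V(x)$ and $V(xu)$ are $O_S(S^{-1/2})$. Put $z=x\cdot S^wY$. Then $xu\cdot S^wY=zv$ with $|v|_S\lesssim S^{-1/2}$. Applying \eqref{e:holder} with $r=S^{1-1/(2s)}$, we get $V(zv)-V(z)=O_S(S^{-1/(2s)})$. So the right side changes by $O(S^{-1/(2s)})$. This is (II).

\smallskip
\emph{Step 4.} By Lemma~\ref{L:faithful}, $b$ is a linear function of $(\pi_i(b))_{i\ne j}$ for each $j$. The induction that ends the previous proof now shows that $b$ is weakly $G_\infty$-invariant.

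Average the weak identity $b(x)=b(xu)$ against $\psi_S(u)$, with $S$ a small power of $t$. On $B(S^{1/2})$ the result differs from $\bar b=\int b\,\psi_S$ by $O(S^{-1/2})$. Hence $b=\bar b$ weakly. For $X\in U_i$ it follows that, weakly,
\[
\big(V(x\cdot X)-V(x)\big)^\ab=\int_0^1A_0(x\cdot\tau X)X\,d\tau\ \in\ \bar bX+V^{(i-1)} .
\]
By \eqref{e:holder}, on bounded sets the left side changes by $O(\lambda^{1/s})$ when $x$ moves by a Euclidean distance $\lambda\ge1/t$. Testing against a bump function whose width $\lambda$ is a small negative power of $t$ gives the pointwise estimate.
\end{proof}

\section{Proof of Theorems~\ref{T:A}, \ref{T:B}, \ref{T:C}}\label{sec:proofs}

Under the hypotheses of each theorem (with $\beta<1$ in Theorem~\ref{T:A}), rescaling gives a bi-Lipschitz embedding of a ball of $G_\infty$ into $H_\infty$, and the dimensions agree. Its Pansu differential is a graded isomorphism \cite{P83,P89}. So we may regard $\g$ and $\h$ as two brackets on the space $\g_\infty$, each equal to the graded bracket plus terms of higher degree.

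Let $f$ be a $(K,r_0)$-quasi-isometric embedding into $H$ of the ball of radius $R_0\le\infty$ about $0\in G$, where $r_0\ge1$. We may assume that $f$ is measurable. From now on constants may depend on $G$, $H$ and $K$, but not on $r_0$ or $R_0$. The argument has three steps:
\begin{enumerate}
\item We define a notion of flatness for $f$, and convert it into a derivative bound.
\item We show that flatness improves at a polynomial rate as the scale grows.
\item We show that such flatness produces an isomorphism.
\end{enumerate}

\subsection{Flatness}\hfill\\
Use the splitting $V_1=\bigoplus U_i$ and the basis from \S\ref{sub:liouville}. Define $\D_tf(x)\in\operatorname{End}(V_1)$ on basis vectors by
\[
\D_tf(x)X=t^{-1}\big(f(x)^{-1}f(x\cdot tX)\big)^\ab .
\]
It is bounded for $t\ge r_0$. For $T\in\operatorname{End}(V_1)$ with blocks $T_{ji}:U_i\to U_j$, put
\[
[T]_\eps=\max_{j\ge i}\ \eps^{i-j}|T_{ji}| .
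\]
Let $\mathcal K\subset L$ be compact. We say that $f$ is \textbf{$\eps$-flat on $[r,R]$} if, whenever $r\le t\le R$ and $d(0,x_0)\le R$, there is $a=a(x_0,t)\in\mathcal K$ with
\[
[\D_tf(x)-a]_\eps\le\eps\qquad\text{for }d(x,x_0)\le t .
\]
For a basis vector $X$, the vector $\D_{2t}f(x)X$ is the mean of $\D_tf(x)X$ and $\D_tf(x\cdot tX)X$. Hence flatness implies
\begin{equation}\label{e:chain}
[a(x,2t)-a(x,t)]_\eps\lesssim\eps .
\end{equation}

We adapt the norm to $\eps$. On $V_1$ put $\|\sum v_i\|=|\sum\eps^{m-i}v_i|$, where $v_i\in U_i$. Give $V_j$ the quotient norm of $V_1^{\otimes j}$ under the iterated graded bracket. This norm is regular for $\g_\infty$ uniformly in $\eps$, by the Jacobi identity. Elements of $\mathcal K$ and their inverses are uniformly bounded for it, and
\[
\eps^{mj}|v|\lesssim\|v\|\lesssim|v|\qquad(v\in V_j).
\]
For bounded $T\in\operatorname{End}(V_1)$ we have $[T]_\eps\le\|T\|\lesssim[T]_\eps+\eps$. In the norm $\|\cdot\|_\rho$, the brackets of $\g$ and $\h$ differ from the graded one by $O(\eps^{-2ms}/\rho)$.

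Put $\alpha=\eps\log(1/\eps)$ and $C_1=2ms+m+2$. For $a\in L$ let $H_a$ be the group whose bracket is that of $H$ transported by $a^{-1}$.

\begin{lemma}\label{L:model}
Fix $M$. Let $f$ be $\eps$-flat on $[r,R]$, with $r\ge r_0$. Let $d(0,x_0)\le R/2$ and $\eps^{-C_1}r\le\rho\le\eps^{M+C_1}R$. Then there are $a\in\mathcal K$ and a smooth map $F$ from $\{x\in G:\|x\|_{\eps^{-M}\rho}\le1\}$ to $H_a$ such that
\[
\|A(F)\|_\rho\lesssim\alpha,\qquad\|\Delta(f_0,F)\|_\rho\lesssim\alpha,\qquad[a-\D_rf(x_0)]_\eps\lesssim\alpha ,
\]
where $f_0(x)=a^{-1}\big(f(x_0)^{-1}f(x_0x)\big)$.
\end{lemma}

\begin{proof}
Choose scales $t$ and $t_1$ of the form $2^kr$, with $t\asymp\eps^{m+1}\rho$ and $t_1\asymp\eps^{-M-m-1}\rho$. Put $a=a(x_0,t_1)$. All the points $x_0x$ that we need are within distance $t_1$ of $x_0$. Applying \eqref{e:chain} $O(\log(1/\eps))$ times at each of them gives
\[
\|\D_tf_0(x)-I\|\lesssim\alpha .
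\]
Each column of $\D_{t_1}f(x_0)$ is an average of columns of $\D_rf$ along a segment. The bound on $[a-\D_rf(x_0)]_\eps$ is obtained from \eqref{e:chain} in the same way, with a constant that depends on $\log(\rho/r)/\log(1/\eps)$; we use it only when this ratio is bounded.

The component of $f_0(x)^{-1}f_0(x\cdot tX)$ in $V_k$ is $O(t^k)$. For $k\ge2$ its norm $\|\cdot\|_\rho$ is therefore $O((t/\rho)^2)$, whereas $\|tX\|_\rho\ge\eps^mt/\rho$. Thus this increment differs from $tX$ by $O(\alpha\|tX\|_\rho)$ in the norm $\|\cdot\|_\rho$.

Let $u$ be a multiple of $X$ with $\|u\|_\rho\lesssim1$. Cut the segment from $x$ to $xu$ into $O(1/\|tX\|_\rho)$ pieces of length $t$ and one shorter piece, which contributes $O(t/\rho)$. Multiplying the increments, we obtain
\[
\|f_0(x)^{-1}f_0(xu)-u\|_\rho\lesssim\alpha .
\]
In the norm $\|\cdot\|_\rho$ both brackets are regular and differ by $O(\eps)$. So by \eqref{e:ballbox} the estimate holds for all $u$ with $\|u\|_\rho\le1$. Now take $F=f_0^\rho$, as in Lemma~\ref{L:smooth}.
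\end{proof}

\subsection{Improvement of flatness}

\begin{prop}\label{P:improve}
Assume that $G_\infty$ has no isolated factor. There are $\sigma\in(0,1)$ and $C_2$, depending only on $G_\infty$, and there are $\eps_0>0$ and a compact set $\mathcal K\subset L$, such that the following holds with $\eps_k=\eps_0^{(1+\sigma)^k}$. For all sufficiently large $k$, independently of $r_0$ and $R_0$, the map $f$ is $\eps_k$-flat on $[\eps_k^{-C_2}r_0,\ \eps_k^{C_2}R_0]$.
\end{prop}

\begin{proof}
\emph{Initial flatness.} For each fixed $\eps_0$ there is $C$ such that $f$ is $\eps_0$-flat on $[Cr_0,R_0/C]$. Here $\mathcal K=\mathcal K_0$ can be chosen independently of $\eps_0$.

Suppose not. Then there is a sequence of maps, centers and scales $t$ that violate flatness, with $t/r_0\to\infty$ and $R_0/t\to\infty$. After recentering and rescaling, a subsequence converges locally uniformly to a bi-Lipschitz embedding $g:G_\infty\to G_\infty$. Its constant is bounded in terms of $K$. It is onto, by invariance of domain. By Proposition~\ref{P:liouville}, the diagonal part of $Dg$ is a constant $a$ lying in a fixed compact set $\mathcal K_0$. Integrating along almost every line and using continuity, we get $[\D_1g(x)-a]_{\eps_0}=0$ for all $x$. This is a contradiction.

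\smallskip
\emph{The inductive step.} Let $\theta_0$ be as in Proposition~\ref{P:linliouville}. Choose $M_1$ so that
\[
\min(\theta_0,1)\,M_1\ge ms+m+2 .
\]
Put $M=2M_1+1$, let $c$ be given by Theorem~\ref{T:lin} for $2M$, and put $\sigma=c/(2m+2)$.

We claim that there is $C_3$ with the following property. If $\eps$ is small and $f$ is $\eps$-flat on $[r,R]$, with $r\ge r_0$, then $f$ is $\eps^{1+\sigma}$-flat on $[\eps^{-C_3}r,\eps^{C_3}R]$. In doing so $\mathcal K$ is replaced by an $O(\alpha)$-neighborhood of itself.

Take $t$ in the new range, and $x_0$ with $d(0,x_0)\le\eps^{C_3}R$. Put $\tau=\eps^{-M_1}$ and $\rho=t/\tau$. For large $C_3$, Lemma~\ref{L:model} provides $a$ and $F$. Since $\rho\ge\eps^{M_1-C_3}$, a large $C_3$ also ensures that, on the region in question, the group laws and left-invariant frames of $G$, $H_a$ and $G_\infty$ agree to within $\eps^2$ in $\|\cdot\|_\rho$. So we may regard $F$ as a map of $G_\infty$, still with $\|A(F)\|_\rho\lesssim\alpha$.

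Theorem~\ref{T:lin}(a), applied in the norm $\|\cdot\|_\rho$, gives a field $V$ with $\|\nabla V-A(F)\|_\rho\lesssim\alpha^{1+c}$. Put $\D_tV(x)X=t^{-1}(V(x\cdot tX)-V(x))^\ab$ for basis vectors $X$. Integrate the first layer along the segment from $x$ to $x\cdot tX$. Replacing $F$ by $f_0$ at its endpoints costs $O(\eps^{-m}/\tau)$. Hence, for $d(0,x)\le t$,
\begin{equation}\label{e:compare}
\|\D_tf_0(x)-I-\D_tV(x)\|\lesssim\alpha^{1+c},\qquad\|\D_tV(x)\|\lesssim\alpha .
\end{equation}

Now return to the fixed norm. The field $V$ is defined on $B(\tau^2\rho)$, and $|\nabla V|_\rho\lesssim\eps^{-ms}$. Conjugate by the automorphism $\delta_\rho$ and apply Proposition~\ref{P:linliouville} with parameter $\tau$. We obtain $\bar b\in\mfl$ with
\[
[\D_tV(x)-\bar b]_\eps\lesssim\eps^{-ms-m}\tau^{-\theta_0}\le\eps^2\qquad(d(0,x)\le t).
\]
By \eqref{e:compare}, $|\bar b|\lesssim\alpha$. So $a'=a\exp\bar b\in L$ satisfies $[\D_tf(x_0x)-a']_\eps\lesssim\alpha^{1+c}$. Therefore
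\[
[\D_tf(x_0x)-a']_{\eps^{1+\sigma}}\lesssim\eps^{-m\sigma}\alpha^{1+c},
\]
and for small $\eps$ the left side is at most $\eps^{1+\sigma}$. This proves the claim.

\smallskip
\emph{Iteration.} Take $\eps_0$ small. Then $\sum\eps_k\log(1/\eps_k)$ is small, so all the sets $\mathcal K$ lie in one compact set and the constants above are uniform in $k$. After $k$ steps, each end of the range has moved by a factor $\prod_{i<k}\eps_i^{-C_3}\le\eps_k^{-C_3/\sigma}$. We may therefore take $C_2=C_3/\sigma+1$.
\end{proof}

\subsection{From flatness to an isomorphism}\hfill\\
The next statement makes no use of the hypothesis on isolated factors. Like Lemma~\ref{L:model}, it also holds for the trivial splitting $m=1$ with $\mathcal K=\{I\}$.

\begin{prop}\label{P:iso}
For every $C_4$ there is $C_5$, depending only on $C_4$, $G$ and $H$, with the following property. Suppose that $\eps$ is small, that $r=\eps^{-C_4}\ge r_0$, and that $f$ is $\eps$-flat on $[r,\eps^{-C_5}]$. Then there is an isomorphism $\Phi:\g\to\h$ whose induced map $\Phi^\ab$ on $V_1$ satisfies $[\Phi^\ab-\D_rf(0)]_\eps\lesssim\alpha$.
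\end{prop}

\begin{proof}
For a linear map $\varphi:\g\to\h$, let $\operatorname{def}(\varphi)$ be the Euclidean norm of the bilinear map $\varphi[X,Y]-[\varphi X,\varphi Y]$, with respect to the fixed norm $|\cdot|$. Its square is a polynomial in $\varphi$. Its zero set is the nonempty set of homomorphisms. By the H\"ormander--\L ojasiewicz inequality \cite{Hormander}, there is $\nu=\nu(G,H)$ such that
\begin{equation}\label{e:loj}
\operatorname{dist}\big(\varphi,\operatorname{Hom}(\g,\h)\big)^\nu\lesssim(1+|\varphi|)^\nu\operatorname{def}(\varphi).
\end{equation}

Put $\rho=\eps^{-C_1}r$ and $C_6=s(m+C_1+C_4)$, so that $\eps^{C_6}|v|\lesssim\|v\|_\rho\lesssim|v|$. Let $N$ be large, and put $C_5=2N+2C_1+C_4$. Apply Lemma~\ref{L:model} with $x_0=0$ and $M=2N$. Then apply Proposition~\ref{P:average} in the norm $\|\cdot\|_\rho$, with parameter $\alpha$, and compose the resulting linear map with $a$. We get $\varphi:\g\to\h$ with
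\[
\|\varphi-a\|_\rho\lesssim\alpha,\qquad|\varphi|\lesssim\eps^{-C_6},\qquad\operatorname{def}(\varphi)\lesssim\alpha^N\eps^{-C_6}.
\]
The exponent $C_6$ does not depend on $N$. So for large $N$, \eqref{e:loj} gives a homomorphism $\Phi$ with $|\Phi-\varphi|\le\eps^{C_6+1}$. Then $\|\Phi-a\|_\rho\lesssim\alpha$. Hence $\Phi$ is invertible, and $[\Phi^\ab-a]_\eps\lesssim\alpha$. The last estimate of Lemma~\ref{L:model} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:A}}\hfill\\
Let $C_2$ and $\sigma$ be given by Proposition~\ref{P:improve}. Let $C_5$ be given by Proposition~\ref{P:iso} for $C_4=C_2+1$. Choose $\beta\in(0,1)$ with $2\beta(C_2+C_5)\le1$.

Let $f$ be a $(K,R_0^\beta)$-quasi-isometric embedding of a ball of large radius $R_0$. Since $\sigma<1$, one of the numbers $\eps=\eps_k$ lies between $R_0^{-2\beta}$ and $R_0^{-\beta}$. Then $r_0=R_0^\beta\le1/\eps$ and $\eps^{C_2}R_0\ge\eps^{-C_5}$. So $f$ is $\eps$-flat on $[\eps^{-C_4},\eps^{-C_5}]$, and $G\cong H$ by Proposition~\ref{P:iso}.

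The first assertion of the theorem follows, since quasi-isometric groups have the same dimension.\qed

\subsection{Proof of Theorems~\ref{T:B} and \ref{T:C}}\hfill\\
We shall use the fact that the image of a real algebraic group under an algebraic homomorphism is closed in the Euclidean topology. The isomorphisms $\g\to\h$, if there are any, form a coset of the full automorphism group of $\g$. So the set of their first-layer maps is closed in $\mathrm{GL}(V_1)$, and the set of their diagonal parts is closed in $L$.

For Theorem~\ref{T:B}, let $\tilde f:G\to H$ be a quasi-isometry, so that $R_0=\infty$. By Proposition~\ref{P:improve} there is $\eta\in(0,1)$, depending only on $G_\infty$, with the following property. For large $t$ and every $x$, the blocks of $\D_t\tilde f(x)$ with $j\ge i$ are within $O(t^{-\eta})$ of those of some $a(x,t)\in\mathcal K$.

By \eqref{e:chain}, $a(x,2^kt)$ converges as $k\to\infty$, and the limit is within $O(t^{-\eta})$ of $a(x,t)$. The limit is independent of $x$, since any two points eventually lie in a common ball in the definition of flatness. It is also independent of $t$: cutting a very long segment into pieces of length $2^kt$ identifies it with the limit of the diagonal part of $\D_{t'}\tilde f(x)$ as $t'\to\infty$. Call this limit $a$.

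By Proposition~\ref{P:iso}, $a$ is a limit of diagonal parts of isomorphisms. Hence it is the diagonal part of an isomorphism $\Phi$. The map $f=\Phi^{-1}\circ\tilde f$ then satisfies the required estimate for basis vectors $X$, with error $O(t^{1-\eta})$.

For a general unit vector $X$, write $X^\ab=\sum x_kX_k$ in the basis, and put $n=\lceil\sqrt t\,\rceil$. By the Baker--Campbell--Hausdorff formula, $\big(\prod_k(tx_k/n)X_k\big)^n$ differs from $tX$ by $O_t(t^{-1/2})$. So the two points are at distance $O(t^{1-1/(2s)})$. Summing the estimates over the segments of this polygonal path proves Theorem~\ref{T:B}, with $\theta=\max(1-\eta/2,\,1-1/(2s))$.

\smallskip
For Theorem~\ref{T:C}, note that every blow-down of $f$ induces $T$ on the abelianization. So $T$ is the first layer of a Pansu differential, which is a graded isomorphism $\g_\infty\to\h_\infty$. Use this isomorphism to identify the two cones, so that $T=I$. Take $m=1$ and $\mathcal K=\{I\}$, and assume $\theta>0$, as we may.

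The hypothesis gives $\D_tf=I+O(t^{\theta-1})$. So $f$ is $\eps$-flat on $[\eps^{-C_4},\infty)$ for all small $\eps$, with $C_4=2/(1-\theta)$. By Proposition~\ref{P:iso}, $I$ is a limit of first-layer maps of isomorphisms. It is therefore such a map itself.\qed

\subsection{Proof of Corollary~\ref{C:D}}\hfill\\
Lattices in nilpotent Lie groups are cocompact, so the first assertion follows from Theorem~\ref{T:A}.

A bi-Lipschitz bijection $\Gamma\to\Lambda$ extends to a quasi-isometry $G\to H$. Compose it with the inverse of the isomorphism $\Phi$ from Theorem~\ref{T:B}, and let $g$ be a blow-down of the result. The rescaled counting measures of a lattice converge to Haar measure divided by the covolume. Hence $g$ has constant Jacobian, equal to the ratio of the covolumes of $\Phi^{-1}(\Lambda)$ and $\Gamma$. By Theorem~\ref{T:B}, $Dg$ is unipotent on $V_1$, and therefore on $\g_\infty$. So this ratio is $1$.

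Conversely, suppose that two lattices in $G$ have the same covolume. Each of them tiles $G$ by translates of a bounded fundamental domain, and all the tiles have the same volume. Hall's marriage theorem matches the tiles of one tiling bijectively with intersecting tiles of the other. This gives a bijection between the lattices with bounded displacement, and such a bijection is bi-Lipschitz.\qed

\end{document}
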